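\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{sqrtlemma}{Square Root Lemma}
\newtheorem*{poslemma}{Positivity Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\tp}{^{\mathsf T}}
\DeclareMathOperator{\xc}{xc}
\DeclareMathOperator{\sxc}{sxc}
\DeclareMathOperator{\rk}{rk_{psd}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\enc}{enc}
\DeclareMathOperator{\conv}{conv}

\title{Approximate Extension Complexity of\\ Independent Set Polytopes}
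\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We determine how large an extended formulation must be in order to approximate the independent set polytope of a worst-case $n$-node graph within a factor $r$. Throughout the range $1\le r\le\sqrt n$ the answer is exponential in $n/r^{2+o(1)}$, for linear and for semidefinite programs. In particular, the known $O(\sqrt n)$-approximation by a linear-size LP cannot be improved to $n^{1/2-\epsilon}$ by any SDP of size $2^{n^{\epsilon}}$, even one designed for the given graph. Exponential lower bounds were previously known for constant factors. Our graphs come from a simple random construction, and one graph is hard for all $r$ at once.
\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{independent set polytope} $P_G$ of a graph $G$ is the convex hull of the indicator vectors of its independent sets. An extended formulation writes $P_G$ as an affine image of the feasible region of a linear or semidefinite program. The program may depend on $G$ in an arbitrary way, and only the node weights are left as input.

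Exact formulations are by now well understood. Fiorini et al.~\cite{FMPTW} proved an LP lower bound of $2^{\Omega(\sqrt n)}$ for some $n$-node graphs. G\"o\"os, Jain, and Watson~\cite{GJW} raised this to $2^{\Omega(n/\log n)}$ and conjectured $2^{\Omega(n)}$ for their graphs. Explicit graphs with a $2^{\Omega(n)}$ bound, for LPs and SDPs, were recently found in~\cite{BI}.

Convex programs for NP-hard problems are mostly used as relaxations, so one also wants to know what approximation a given size can buy. For $r\ge1$, let $\sxc_r(P)$ be the least $R$ for which some set $Q$ with
\[
P~\subseteq~Q~\subseteq~rP
\]
is an affine image of an affine slice of the cone of $R\times R$ positive semidefinite (psd) matrices. Define $\xc_r(P)$ in the same way using the cone $\R_{\ge0}^R$. Diagonal matrices show that $\sxc_r(P)\le\xc_r(P)$.

\paragraph{\boldmath Between a constant and $\sqrt n$.}
Braverman and Moitra~\cite{BM} showed that a small LP that must serve \emph{all} $n$-node graphs cannot approximate the independence number within $n^{1-\epsilon}$. This fails when the program may depend on the graph. Bazzi, Fiorini, Pokutta, and Svensson~\cite{BFPS}, adapting an argument of Feige and Jozeph~\cite{FJ}, gave every $P_G$ an LP of size $O(n)$ with ratio $O(\sqrt n)$. They also ruled out constant ratios at polynomial size. The size bound for constant ratios became $2^{n^{\Omega(1)}}$ through~\cite{KMR}, and the exponential bounds of~\cite[Theorem~B.1]{BI} cover every fixed ratio. To our knowledge, it remained open whether $\sqrt n$ is the right threshold, and how the size depends on the ratio, even for LPs.

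\subsection{Our result}

We answer both questions. Logarithms are in base $2$, and we write $\eta(r):=\sqrt{\log(4r)\cdot\log\log(4r)}$.

\begin{theorem}\label{thm:main}
There is a constant $C$ and a family of $n$-node graphs $G$ such that, for every $r\ge 1$,
\[
\log\sxc_r(P_G)~\ge~\frac{n}{r^2\cdot 2^{C\eta(r)}}.
\]
\end{theorem}

The factor $2^{C\eta(r)}$ is $r^{o(1)}$ as $r\to\infty$. Up to this factor, LPs match the bound for every packing problem. Call $P$ a \emph{packing polytope} if it is the convex hull of the indicator vectors of a nonempty family of sets that is closed under taking subsets. The next statement is an easy extension of the argument in~\cite{FJ,BFPS}.

\begin{theorem}\label{thm:upper}
Every packing polytope $P\subseteq\R^n$ has $\log\xc_r(P)\le O(n\log(2r)/r^2)$ for $1\le r\le\sqrt n$.
\end{theorem}

Thus, in the worst case and up to $r^{o(1)}$ in the exponent, SDPs are no better than LPs at any ratio, and graphs are as hard as arbitrary set systems. The following two consequences are immediate.

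\begin{corollary}
For fixed $0<\epsilon<1/2$ and $r=n^{1/2-\epsilon}$, the maxima of $\xc_r(P_G)$ and of $\sxc_r(P_G)$ over $n$-node graphs are both $2^{n^{2\epsilon\pm o(1)}}$. For the graphs of Theorem~\ref{thm:main}, every polynomial-size SDP has ratio at least $\sqrt n/2^{O(\sqrt{\log n\log\log n})}$.
\end{corollary}

The lower bound uses only $0/1$ weights, so it already applies to estimating the independence number of induced subgraphs of $G$.

Two things are left open. We do not know whether the factor $2^{C\eta(r)}$ can be made polylogarithmic in $r$. Also, unlike the graphs of~\cite{GJW,BI}, ours are not explicit. They can be sampled in polynomial time, and the only property required of the random choices is the expansion used in Section~\ref{sec:independence}.

\subsection{Our approach}

As in~\cite{GJW}, we take a constraint system over $\F_2$ and pass to its conflict graph~\cite{FGLSS}. Each of $M$ tests reads $q$ variables, and the graph has a node for each of the $2^q$ possible answers to each test. An objective function selects, for each test, a random coset of a very small subspace of $\F_2^q$. A random assignment then passes a test with probability about $2^{-q}$. The gap $r$ is therefore about $2^q$, as in PCPs with amortized query complexity close to one~\cite{ST}.

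This accounts for the exponent $2$. A random objective has no good assignment once there are about $r$ tests per variable, and each test contributes about $r$ nodes. So there are about $n/r^2$ variables, and we prove a lower bound that is exponential in nearly this number.

There is no room here for a lifting gadget. Replacing each variable by even two bits would square the number of nodes per test and lose a power of $r$. We therefore bound the psd rank of the unlifted matrix directly. Every loss in the argument has to be $2^{o(q)}$, although $q$ may be as large as $\frac12\log n$.

\emph{Related techniques.}
The link between expansion and local independence, and the resulting sum-of-squares trade-offs, are due to Grigoriev~\cite{Gri}, Schoenebeck~\cite{Sch}, and Kothari, Mori, O'Donnell, and Witmer~\cite{KMOW}. Testing against the low-degree part of a planted distribution is the pseudo-calibration of~\cite{BHKKMP}, which Brown-Cohen and Raghavendra~\cite{BR} applied to LPs. The plan of replacing psd factors by squares of low-degree polynomials is due to Lee, Raghavendra, and Steurer~\cite{LRS}. Exponential psd rank bounds were obtained this year in~\cite{OAI,KL,BI}; noise is central to~\cite{KL}, and bounded independence to~\cite{BI}. We claim no priority for this general method. We prove, from scratch, a version for large alphabets $\Sigma$ whose losses in our application are polynomial in $\log|\Sigma|$.

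\subsection{Background}

The \emph{psd rank} $\rk(A)$ of a nonnegative matrix $A$ is the least $R$ such that $A_{x,b}=\tr(F(x)\Gamma(b))$ for some psd $R\times R$ matrices $F(x)$ and $\Gamma(b)$. We use the semidefinite form of Yannakakis's factorization theorem~\cite{Yan,GRT}.

\begin{fact}\label{fact:slack}
Let $Q$ be an affine image of an affine slice of the $R\times R$ psd cone. Given finitely many points $z_x\in Q$ and affine functions $\ell_b$ that are nonnegative on $Q$, the matrix $(\ell_b(z_x))_{x,b}$ has psd rank at most $R+1$.
\end{fact}

We also need to rescale factorizations, as in~\cite{BDP}. The following simple version is enough.

\begin{fact}\label{fact:scale}
A nonzero matrix $A$ with entries in $[0,1]$ and psd rank $R$ has a factorization of size $R$ with $\tr F(x)\le1$ and $\tr\Gamma(b)\le R$ for all $x,b$.
\end{fact}

\begin{proof}
In a factorization of minimum size the matrices $\Gamma(b)$ have no common kernel. So the matrix $\bar\Gamma$ of largest determinant in their convex hull is positive definite. Conjugate each $\Gamma(b)$ by $\bar\Gamma^{-1/2}$ and each $F(x)$ by $\bar\Gamma^{1/2}$, so that now $\bar\Gamma=I$. The derivative of $\det$ at $I$ in the direction $\Gamma(b)-I$ is nonpositive, which gives $\tr\Gamma(b)\le R$. Finally, $\tr F(x)=\tr(F(x)\bar\Gamma)$ is a convex combination of entries of $A$.
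\end{proof}

\section{Agreement Problem}\label{sec:agreement}

\subsection{Definition}

Fix an alphabet $\Sigma=\F_2^m$ and a code $\enc\colon\calX\to\Sigma^M$ with $\calX$ finite. For $y,b\in\Sigma^M$, let $\agr(y,b)$ be the fraction of coordinates $j\in[M]$ with $y_j=b_j$. A word $b$ is \emph{$\theta$-far} if $\agr(\enc(x),b)\le\theta$ for all $x\in\calX$. Given a set $\calB$ of $\theta$-far words, the \emph{agreement matrix} is the nonnegative matrix
\[
A_{x,b}~:=~\theta-\agr(\enc(x),b),\qquad x\in\calX,\ b\in\calB.
\]
The code is \emph{$D$-wise uniform} if, for uniformly random $x$, any set of at most $D$ coordinates of $\enc(x)$ is jointly uniform.

\subsection{Statement of result}

Our main technical theorem says that the agreement matrix has large psd rank whenever the code is locally uniform and $\calB$ contains almost all words.

\begin{theorem}\label{thm:agreement}
Let $k\ge1$ and $\lambda\ge2$ be integers with $eM|\Sigma|/k\le2^\lambda$. Put $d:=5\lambda k$ and $\theta:=1/(16\lambda)$, and assume $2d\le M$. Suppose that the code is $2d$-wise uniform, and that $\calB$ is a set of $\theta$-far words that misses at most a $\frac14\theta^2 2^{-\lambda d}$ fraction of $\Sigma^M$. Then
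\[
\rk(A)~\ge~2^{k/13}/\sqrt{192\lambda}.
\]
\end{theorem}

We apply this to a code in which each symbol depends on only slightly more bits of $x$ than it contains. A code on $\calX=\F_2^{qN}$ is \emph{$q$-local} if each symbol has the form $\enc(x)_j=h(x|_j)$, where $x|_j\in\F_2^q$ lists the values of $q$ distinct variables. We call this list of variables the $j$-th \emph{test}. Let $q_0$ be a sufficiently large absolute constant, and put $t=t(q):=\lceil\sqrt{q/\log q}\,\rceil$.

\begin{lemma}\label{lem:code}
For all $q\ge q_0$ and $N\ge1$ there is a $q$-local code $\enc\colon\F_2^{qN}\to\Sigma^M$, with $\Sigma=\F_2^m$, such that
\begin{enumerate}
\item[(a)] $q-t\log(q+1)\le m\le q$ and $M=|\Sigma|\,qN$;
\item[(b)] all but a $2^{-5qN}$ fraction of the words are $(6/|\Sigma|)$-far;
\item[(c)] the code is $D$-wise uniform for every $D\le 2^{-9q/t}N/q$.
\end{enumerate}
\end{lemma}

We prove Lemma~\ref{lem:code} in Section~\ref{sec:code} and Theorem~\ref{thm:agreement} in Section~\ref{sec:lower}.

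\section{Reductions}

\subsection{From agreement to independent sets}\label{sec:reduction}

The \emph{conflict graph} $K$ of a $q$-local code has the $M2^q$ nodes $(j,a)$, where $j\in[M]$ and $a\in\F_2^q$. The node $(j,a)$ stands for the partial assignment $x|_j=a$. Two nodes are adjacent if they give different values to some variable. For an assignment $x$ and a word $b$, put
\[
I_x:=\{(j,x|_j):j\in[M]\},\qquad W_b:=\{(j,a):h(a)=b_j\}.
\]
Pairwise consistent partial assignments have a common extension. Hence the independent sets of $K$ are exactly the subsets of the sets $I_x$. Moreover,
\[
|I_x\cap W_b|~=~M\cdot\agr(\enc(x),b).
\]

Let $G$ be any graph that contains $K$ as an induced subgraph, and let $\calB$ be a set of $(\theta/r)$-far words. For $b\in\calB$, the affine function
\[
\ell_b(z)~:=~\theta-\frac1M\sum_{v\in W_b}z_v
\]
is nonnegative on $rP_G$. Its value at the indicator vector of $I_x$, which lies in $P_G$, is $A_{x,b}$. Fact~\ref{fact:slack} now gives
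\begin{equation}\label{eq:reduction}
\sxc_r(P_G)~\ge~\rk(A)-1.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:main}}

\emph{The graph.}
For each $q\ge q_0$ such that $N_q:=\lfloor n/(q^34^q)\rfloor$ is positive, take the conflict graph of the code from Lemma~\ref{lem:code} with $N=N_q$. It has at most $q4^qN_q\le n/q^2$ nodes. Let $G$ be the disjoint union of these graphs, padded with isolated nodes to $n$ nodes in total.

\emph{The parameters.}
Given $r$, choose the least $q\ge q_0$ such that
\[
q-t\log(q+1)~\ge~\log(480qr).
\]
Since $t\log(q+1)=O(\sqrt{q\log q})$, we have $q\le\log r+O(\eta(r))$ and $\sqrt{q\log q}=O(\eta(r))$. Set
\[
N:=N_q,\qquad \lambda:=5q,\qquad k:=\bigl\lfloor 2^{-9q/t}N/(50q^2)\bigr\rfloor.
\]
As $q/t\le\sqrt{q\log q}$, there is an absolute constant $C_1$ with
\[
k~\ge~\frac{2^{-9q/t}\,n}{50q^54^q}-2~\ge~\frac{n}{r^22^{C_1\eta(r)}}-2.
\]
Write $L:=n/(r^22^{C\eta(r)})$; we must show that $\sxc_r(P_G)\ge2^L$. This is trivial if $L\le1$, because a bounded set with two or more points has no formulation of size $1$. So assume $L>1$. Since $\log q=O(\eta(r))$, a large enough $C$ ensures
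\begin{equation}\label{eq:klarge}
k~\ge~13\bigl(L+1+\log(960q)\bigr).
\end{equation}

\emph{The hypotheses.}
We check the conditions of Theorem~\ref{thm:agreement}, in which now $d=25qk$ and $\theta=1/(80q)$. Take $q_0$ large enough that $t\ge9$ and $100q^2\le2^q$.
\begin{itemize}
\item Since $k\ge1$, we have $k\ge2^{-9q/t}N/(100q^2)\ge N/4^q$. Therefore $eM|\Sigma|/k\le eq\,2^{4q}\le2^\lambda$.
\item We have $2d\le2^{-9q/t}N/q\le M$, so the code is $2d$-wise uniform by Lemma~\ref{lem:code}(c).
\item Let $\calB$ be the set of $(6/|\Sigma|)$-far words. Our choice of $q$ gives $|\Sigma|\ge480qr$, so these words are $(\theta/r)$-far. By Lemma~\ref{lem:code}(b), $\calB$ misses at most a $2^{-5qN}$ fraction of the words. This is less than $\frac14\theta^22^{-\lambda d}$, because $\lambda d\le5N/2$.
\end{itemize}
Theorem~\ref{thm:agreement} and \eqref{eq:klarge} give $\rk(A)\ge2^{L+1}$. By \eqref{eq:reduction}, $\sxc_r(P_G)\ge2^L$. \qed

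\section{Our Code}\label{sec:code}

In this section we prove Lemma~\ref{lem:code}.

\subsection{Construction}

Let $\calD\subseteq\F_2^q$ be a maximal subspace whose nonzero vectors all have Hamming weight greater than $t$. By maximality, every vector of $\F_2^q$ is within distance $t$ of $\calD$. Hence $|\calD|\cdot(q+1)^t\ge2^q$. Let $m:=\dim\calD$, and let $h\colon\F_2^q\to\F_2^m$ be given by a matrix whose rows form a basis of $\calD$.

Split the $qN$ variables into $q$ groups of size $N$. Each of $M:=2^mqN$ tests picks one variable from each group, with all choices uniform and independent. This defines the code, and (a) holds.

For (b), fix $x$ and let $b$ be uniform. The number of coordinates where $b$ agrees with $\enc(x)$ is binomial with mean $qN$. By a Chernoff bound it reaches $6qN$ with probability at most $2^{-6qN}$. A union bound over the $2^{qN}$ choices of $x$ proves (b), whichever tests were picked.

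\subsection{Checking local uniformity}\label{sec:independence}

Let $J$ be a set of $u$ tests. Go through their $qu$ positions test by test, and call a position a \emph{repeat} if its variable has already been seen. Say that $J$ \emph{expands} if it has fewer than $tu/2$ repeats.

Suppose every nonempty set of at most $D$ tests expands. We claim that the code is $D$-wise uniform. If not, then by linearity there is a nonempty set $J$ of at most $D$ tests, together with nonzero vectors $c_j\in\calD$ for $j\in J$, such that $\sum_{j\in J}\langle c_j,x|_j\rangle$ vanishes identically. The supports of the $c_j$ contain more than $t|J|$ positions, and each variable occupies an even number of them. So at least half of these positions are repeats, a contradiction.

It remains to bound the probability that some set of $u\le2^{-9q/t}N/q$ tests fails to expand. Conditioned on all earlier choices, a position is a repeat with probability at most $u/N$. Put $v:=\lceil tu/2\rceil$. Since $t\ge9>2e$, a fixed set fails with probability at most
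\[
\binom{qu}{v}\Bigl(\frac uN\Bigr)^v~\le~\Bigl(\frac{2eq}{t}\cdot\frac uN\Bigr)^v~\le~\Bigl(\frac{qu}{N}\Bigr)^{tu/2}.
\]
There are at most $(eM/u)^u$ sets of size $u$. Using $t/2-1\ge t/3$, some set of size $u$ fails with probability at most
\[
\Bigl[\,eq^22^q\Bigl(\frac{qu}{N}\Bigr)^{t/2-1}\Bigr]^u~\le~\bigl[\,2^{2q}\cdot2^{-3q}\bigr]^u~=~2^{-qu}.
\]
Summing over $u\ge1$, property (c) holds with probability at least $1-2^{1-q}$. This proves Lemma~\ref{lem:code}. These failure probabilities sum to less than $1/2$ over $q\ge q_0$, so the graph of Theorem~\ref{thm:main} can be sampled as claimed.

\section{PSD Rank Lower Bound}\label{sec:lower}

We now prove Theorem~\ref{thm:agreement}, keeping its notation throughout.

\subsection{High-level intuition}

Suppose we obtain $b$ by keeping a $2\theta$ fraction of the symbols of $\enc(x)$ and rerandomizing the rest. The expression $\theta-\agr(\enc(x),b)$ is then negative on average. This is no contradiction by itself, since such a $b$ is usually not a column of $A$. Low-degree polynomials, however, cannot tell it from a uniform word, and a uniform word almost always is a column.

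We show that a small psd factorization behaves like a low-degree polynomial in this experiment. After noise, its column factor is exponentially close to the square of a polynomial of low degree. A square is nonnegative everywhere, including on the code, and this gives the contradiction.

\subsection{Preliminaries}

\paragraph{Fourier expansion.}
For $T\in\Sigma^M$ let $\chi_T(y):=(-1)^{\sum_j\langle T_j,y_j\rangle}$, and let $|T|$ be the number of $j$ with $T_j\ne0$. Every matrix-valued function on $\Sigma^M$ expands as $\Psi=\sum_T\widehat\Psi(T)\chi_T$. Write $\Psi_{\le j}$ for the part with $|T|\le j$, and say that $\Psi$ has \emph{degree} at most $j$ if $\Psi=\Psi_{\le j}$. With $\|\cdot\|_F$ the Frobenius norm and $y$ uniform, put
\[
\|\Psi\|^2~:=~\E_y\|\Psi(y)\|_F^2~=~\sum_T\|\widehat\Psi(T)\|_F^2.
\]
For $k\le j\le M$,
\begin{equation}\label{eq:count}
\#\{T:|T|\le j\}~\le~(eM|\Sigma|/j)^j~\le~2^{\lambda j}.
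\end{equation}
By Cauchy--Schwarz, for the same $j$ and every $y$,
\begin{equation}\label{eq:sup}
\|\Psi_{\le j}(y)\|_F~\le~2^{\lambda j/2}\,\|\Psi\|.
\end{equation}

\paragraph{Local uniformity.}
If $\Psi$ has degree at most $d$, then $\|\Psi(y)\|_F^2$ is a sum of functions that each depend on at most $2d$ coordinates. Hence, for uniform $x$,
\begin{equation}\label{eq:fool}
\E_x\|\Psi(\enc(x))\|_F^2~=~\|\Psi\|^2.
\end{equation}

\paragraph{Noise.}
Put $\rho:=2\theta=1/(8\lambda)$. Define $(\calN\Psi)(y):=\E\,\Psi(y')$, where each $y'_j$ independently equals $y_j$ with probability $\rho$ and is uniform otherwise. The operator $\calN$ multiplies $\widehat\Psi(T)$ by $\rho^{|T|}$.

\subsection{Proof outline}

The proof rests on two lemmas. In both, $\Gamma$ is a function from $\Sigma^M$ to symmetric $R\times R$ matrices with $0\preceq\Gamma(y)\preceq I$ for all $y$. The first provides a factor of $\calN\Gamma$ with exponentially small Fourier tails. This factor is rectangular; it is not the usual matrix square root.

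\begin{sqrtlemma}
There is a matrix-valued function $\Phi$ with $\Phi(y)\tp\Phi(y)=(\calN\Gamma)(y)$ for all $y$, such that
\[
\|\Phi-\Phi_{\le j}\|^2~\le~4R\,(4/5)^j\qquad\text{for all }j\ge k.
\]
\end{sqrtlemma}

The second says that truncation nearly preserves positivity, even on the code.

\begin{poslemma}
For any psd $R\times R$ matrices $F(x)$ with $\tr F(x)\le1$,
\[
\E_x\tr\bigl(F(x)\cdot(\calN\Gamma)_{\le d}(\enc(x))\bigr)~\ge~-6R\,(4/5)^{k/2}.
\]
\end{poslemma}

\subsection{Deriving the lower bound}

For a real matrix $B$ indexed by $\calX\times\Sigma^M$, view its $x$-th row as a function $B_x$ on $\Sigma^M$, and define
\[
\Lambda(B)~:=~\E_x\,(\calN B_x)_{\le d}(\enc(x)).
\]
Extend $A$ to all of $\calX\times\Sigma^M$ by adding zero columns. We estimate $\Lambda(A)$ in two ways.

\emph{From above.}
Let $A^\circ_{x,b}:=\theta-\agr(\enc(x),b)$ for \emph{all} words $b$. Its rows have degree at most $1$, so truncation has no effect on them, and
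\[
\Lambda(A^\circ)~=~\theta-\rho-(1-\rho)/|\Sigma|~\le~-\theta.
\]
The matrices $A$ and $A^\circ$ differ only in the columns outside $\calB$, and there by at most $1$. So $\|A_x-A^\circ_x\|\le\frac12\theta\,2^{-\lambda d/2}$ for each $x$. Since $\calN$ does not increase $\|\cdot\|$, inequality \eqref{eq:sup} gives $|\Lambda(A)-\Lambda(A^\circ)|\le\theta/2$. Therefore $\Lambda(A)\le-\theta/2$. In particular $A\ne0$.

\emph{From below.}
Let $R:=\rk(A)$. By Fact~\ref{fact:scale} we can write $A_{x,b}=R\cdot\tr(F(x)\Gamma(b))$ with $F(x)$ psd, $\tr F(x)\le1$, and $0\preceq\Gamma(b)\preceq I$. The Positivity Lemma gives $\Lambda(A)\ge-6R^2(4/5)^{k/2}$.

Comparing the two estimates,
\[
R^2~\ge~\frac{\theta}{12}\,(5/4)^{k/2}~=~\frac{(5/4)^{k/2}}{192\lambda}.
\]
As $\frac14\log(5/4)>\frac1{13}$, Theorem~\ref{thm:agreement} follows.

\subsection{Proof of the Positivity Lemma}

Let $H:=\calN\Gamma$, and take $\Phi$ from the Square Root Lemma. Since $H(y)\preceq I$, each $\Phi(y)$ has operator norm at most $1$, and $\|\Phi\|\le\sqrt R$. We truncate $\Phi$ at two different degrees:
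\[
\Phi_0:=\Phi_{\le k},\qquad\Phi_1:=\Phi_{\le d-k},\qquad\epsilon:=2\sqrt R\,(4/5)^{k/2}.
\]
We have $\|\Phi-\Phi_0\|\le\epsilon$. Because $d-k\ge(4\lambda+1)k$ and $(4/5)^4<1/2$, we also have $\|\Phi-\Phi_1\|\le\epsilon\,2^{-\lambda k/2}$. Now consider the identity
\[
H-\Phi_1\tp\Phi_0~=~\Phi\tp(\Phi-\Phi_0)+(\Phi-\Phi_1)\tp\Phi_0.
\]
The first term on the right has norm at most $\epsilon$. By \eqref{eq:sup}, $\|\Phi_0(y)\|_F\le2^{\lambda k/2}\sqrt R$ for all $y$, so the second term has norm at most $\epsilon\sqrt R$.

The product $\Phi_1\tp\Phi_0$ has degree at most $d$. Hence $\Xi:=H_{\le d}-\Phi_1\tp\Phi_0$ is the truncation of the left side above, and $\|\Xi\|\le2\epsilon\sqrt R$. We have obtained the decomposition
\[
H_{\le d}~=~\Phi_0\tp\Phi_0+(\Phi_1-\Phi_0)\tp\Phi_0+\Xi.
\]
Evaluate it at $\enc(x)$ and take the trace against $F(x)$, noting that $\|F(x)\|_F\le1$. The first term contributes a nonnegative amount. Each of $\Phi_0$, $\Phi_1-\Phi_0$, and $\Xi$ has degree at most $d$. So by \eqref{eq:fool} and Cauchy--Schwarz, the other two terms contribute, in expected absolute value, at most
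\[
\|\Phi_1-\Phi_0\|\cdot\|\Phi_0\|+\|\Xi\|~\le~3\epsilon\sqrt R~=~6R\,(4/5)^{k/2}.\tag*{\qed}
\]

\subsection{Proof of the Square Root Lemma}

Put $\delta:=2\rho=1/(4\lambda)$ and $p:=1+\delta$. We build the Gram matrix of the Fourier coefficients of $\Phi$ one coordinate at a time, scaling up the coefficients of degree $i$ by $(3/2)^{i/2}$. The quantity $\tr X^p$ serves as a potential for this Gram matrix $X$. We show that noise pays for the scaling, so the potential never increases.

For a block matrix $X=(X_{T,T'})$ indexed by $T,T'\in\Sigma^\ell$ and a word $y\in\Sigma^\ell$, define
\[
X\langle y\rangle~:=~\sum_{T,T'}(2/3)^{(|T|+|T'|)/2}\,\chi_T(y)\chi_{T'}(y)\,X_{T,T'}.
\]

\begin{claim}\label{clm:step}
Let $(B_s)_{s\in\Sigma}$ be psd matrices of a common size, with mean $\bar B$. There is a psd block matrix $X=(X_{\tau,\tau'})_{\tau,\tau'\in\Sigma}$ such that
\[
X\langle s\rangle=\rho B_s+(1-\rho)\bar B\quad\text{for all }s\in\Sigma,\qquad\text{and}\qquad\tr X^p\le\E_s\tr B_s^p.
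\]
\end{claim}

We first derive the lemma from the claim. Start with $X_M(y):=\Gamma(y)$. For $i=M,\ldots,1$, let $X_{i-1}(y_1,\ldots,y_{i-1})$ be the matrix that the claim produces from the family $B_s:=X_i(y_1,\ldots,y_{i-1},s)$. Thus $X_i(y_1,\ldots,y_i)$ is psd and has $R\times R$ blocks indexed by pairs from $\Sigma^{M-i}$.

The bracket $\langle\cdot\rangle$ is linear and can be evaluated one coordinate at a time. By downward induction on $i$, the matrix
\[
X_i(y_1,\ldots,y_i)\langle y_{i+1},\ldots,y_M\rangle
\]
is therefore the value at $y$ of $\Gamma$ with noise applied to coordinates $i+1,\ldots,M$. Also $\E\tr X_{i-1}^p\le\E\tr X_i^p$. So the final matrix $X:=X_0$ satisfies
\[
X\langle y\rangle=(\calN\Gamma)(y)\quad\text{for all }y,\qquad\text{and}\qquad\tr X^p\le\E_y\tr\Gamma(y)^p\le R.
\]

Factor $X_{T,T'}=Z_T\tp Z_{T'}$, and set $\Phi:=\sum_T(2/3)^{|T|/2}Z_T\chi_T$. Then $\Phi\tp\Phi=\calN\Gamma$. For $k\le i\le M$, let $\Pi_i$ be the projection onto the blocks with $|T|=i$. By \eqref{eq:count} its rank is at most $R\,2^{\lambda i}$. H\"older's inequality for traces gives
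\[
\sum_{|T|=i}\|\widehat\Phi(T)\|_F^2~=~(2/3)^i\tr(X\Pi_i)~\le~(2/3)^i\,R^{1/p}\,(R\,2^{\lambda i})^{\delta/p}~\le~R\,\bigl(\tfrac23\cdot2^{1/4}\bigr)^i~\le~R\,(4/5)^i.
\]
Summing over $i>j$ proves the Square Root Lemma.

\begin{proof}[Proof of Claim~\ref{clm:step}]
\emph{The construction.}
Let $H_s:=\rho B_s+(1-\rho)\bar B$, and let $\Psi(s):=H_s^{1/2}$ be its psd square root. Let $\bar\Psi$ be the mean of $\Psi$, and put
\[
V~:=~\E_s(\Psi(s)-\bar\Psi)^2~=~\sum_{\tau\ne0}\widehat\Psi(\tau)^2~=~\bar B-\bar\Psi^2.
\]
Let $Z$ be the block row whose $\tau$-th block is $(3/2)^{|\tau|/2}\,\widehat\Psi(\tau)$, and set $X:=Z\tp Z$. Then $X\langle s\rangle=\Psi(s)^2=H_s$. The matrix $X$ has the same nonzero eigenvalues as
\[
Y~:=~ZZ\tp~=~\bar\Psi^2+\tfrac32V~=~\bar B+\tfrac12V.
\]
So it remains to show that $g:=\E_s\tr B_s^p-\tr Y^p$ is nonnegative.

\emph{A trace inequality.}
For psd $B$, define
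\[
\Delta(B)~:=~\tr B^p-\tr Y^p-p\tr\bigl(Y^\delta(B-Y)\bigr).
\]
This function is convex, because $B\mapsto\tr B^p$ is~\cite{Bha}. We claim that
\begin{equation}\label{eq:hellinger}
\Delta(B)~\ge~\delta\tr\bigl(Y^\delta(B^{1/2}-Y^{1/2})^2\bigr).
\end{equation}
For a scalar $a>0$, the bounds $a^\delta\ge1+\delta\ln a$ and $\ln\sqrt a\ge1-1/\sqrt a$ give
\[
a^p-1-p(a-1)~\ge~\delta(a\ln a-a+1)~\ge~\delta(\sqrt a-1)^2.
\]
By homogeneity and continuity, for all $a,c\ge0$,
\[
a^p-c^p-pc^\delta(a-c)~\ge~\delta c^\delta(\sqrt a-\sqrt c)^2.
\]
Apply this to each eigenvalue $a_i$ of $B$ and each eigenvalue $c_j$ of $Y$. Sum the results with weights $\langle u_i,v_j\rangle^2$, where $(u_i)$ and $(v_j)$ are the corresponding orthonormal eigenbases. The two sums are exactly the two sides of \eqref{eq:hellinger}.

\emph{The potential does not increase.}
Put $\nu:=\tr(Y^\delta V)\ge0$. We have
\[
\E_s(\Psi(s)-Y^{1/2})^2~=~V+(\bar\Psi-Y^{1/2})^2~\succeq~V.
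\]
So \eqref{eq:hellinger} and convexity yield
\begin{equation}\label{eq:convex}
\delta\nu~\le~\E_s\Delta(H_s)~\le~\rho\,\E_s\Delta(B_s)+(1-\rho)\,\Delta(\bar B).
\end{equation}
Since $\bar B-Y=-V/2$, we have $\E_s\Delta(B_s)=g+p\nu/2$. Next, $\bar B\preceq Y$, and $a\mapsto a^\delta$ is operator monotone~\cite{Bha}. Hence $\tr\bar B^p\le\tr(\bar BY^\delta)=\tr Y^p-\nu/2$, which gives $\Delta(\bar B)\le\delta\nu/2$. Substituting both estimates into \eqref{eq:convex}, and using $\rho p\le2\rho=\delta$, we get
\[
\delta\nu~\le~\rho g+\rho p\nu/2+\delta\nu/2~\le~\rho g+\delta\nu.
\]
Therefore $g\ge0$.
\end{proof}

This completes the proofs of Theorem~\ref{thm:agreement} and Theorem~\ref{thm:main}.

\section{Upper Bound}

Finally we prove Theorem~\ref{thm:upper}. The argument removes large feasible sets greedily, as in~\cite{FJ,BFPS}, and then enumerates the small feasible sets in what remains.

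Let $P$ be the packing polytope of a family $\calF$ of subsets of $[n]$. For $r<4$ the trivial bound $\xc_r(P)\le2^n$ suffices, so assume $4\le r\le\sqrt n$. Choose a maximal collection of disjoint sets $I_1,\ldots,I_u\in\calF$, each of size at least $2n/r$. Then $u\le r/2$. Let $U$ be the set of elements that they do not cover. By maximality, each member of $\calF$ contained in $U$ has size less than $2n/r$.

Put $\ell:=\lceil8n/r^2\rceil$. Let $P_0\subseteq\R^U$ be the convex hull of the indicator vectors of the sets $I\in\calF$ with $I\subseteq U$ and $|I|\le\ell$. Define
\[
Q~:=~[0,1]^{[n]\smallsetminus U}\times\tfrac r2P_0.
\]

\emph{$P\subseteq Q$.}
For $I\in\calF$, the set $I\cap U$ splits into at most $\lceil r/4\rceil\le r/2$ members of $\calF$ of size at most $\ell$. Since $0\in P_0$, its indicator vector lies in $\frac r2P_0$.

\emph{$Q\subseteq rP$.}
For $z\in Q$, the restriction of $z$ to each $I_i$ lies in $P$, and its restriction to $U$ lies in $\frac r2P$. Their sum $z$ lies in $(u+\frac r2)P\subseteq rP$.

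\emph{Size.}
The cube needs at most $2n$ nonnegative variables, and $P_0$ needs one for each generating set. Since $\ell\le9n/r^2$, the total is at most
\[
2n+(en/\ell)^\ell~\le~2n+(er^2/8)^{9n/r^2}~\le~2^{O(n\log(2r)/r^2)}.
\]
The last step uses $n\log(2r)/r^2\ge\frac12\log n$, which holds for $1\le r\le\sqrt n$. \qed

\begin{thebibliography}{99}\small

\bibitem{BHKKMP} B.~Barak, S.~Hopkins, J.~Kelner, P.~Kothari, A.~Moitra, and A.~Potechin. A nearly tight sum-of-squares lower bound for the planted clique problem. \emph{FOCS}, 2016.

\bibitem{BFPS} A.~Bazzi, S.~Fiorini, S.~Pokutta, and O.~Svensson. No small linear program approximates vertex cover within a factor $2-\epsilon$. \emph{Mathematics of Operations Research}, 2019.

\bibitem{Bha} R.~Bhatia. \emph{Matrix Analysis}. Springer, 1997.

\bibitem{BM} M.~Braverman and A.~Moitra. An information complexity approach to extended formulations. \emph{STOC}, 2013.

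\bibitem{BDP} J.~Bri\"et, D.~Dadush, and S.~Pokutta. On the existence of 0/1 polytopes with high semidefinite extension complexity. \emph{Mathematical Programming}, 2015.

\bibitem{BR} J.~Brown-Cohen and P.~Raghavendra. Extended formulation lower bounds for refuting random CSPs. \emph{SODA}, 2020.

\bibitem{BI} Exponential lower bounds for linear and semidefinite formulations and their approximations via bounded independence. arXiv:2612.35578, 2026.

\bibitem{FGLSS} U.~Feige, S.~Goldwasser, L.~Lov\'asz, S.~Safra, and M.~Szegedy. Interactive proofs and the hardness of approximating cliques. \emph{Journal of the ACM}, 1996.

\bibitem{FJ} U.~Feige and S.~Jozeph. Demand queries with preprocessing. \emph{ICALP}, 2014.

\bibitem{FMPTW} S.~Fiorini, S.~Massar, S.~Pokutta, H.~R. Tiwary, and R.~de Wolf. Exponential lower bounds for polytopes in combinatorial optimization. \emph{Journal of the ACM}, 2015.

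\bibitem{GJW} M.~G\"o\"os, R.~Jain, and T.~Watson. Extension complexity of independent set polytopes. \emph{SIAM Journal on Computing}, 2018. arXiv:1604.07062.

\bibitem{GRT} J.~Gouveia, R.~Robinson, and R.~Thomas. Worst-case results for positive semidefinite rank. \emph{Mathematical Programming}, 2015.

\bibitem{Gri} D.~Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theoretical Computer Science}, 2001.

\bibitem{KL} P.~Kothari and A.~Lin. Exponential lower bounds on semidefinite programming relaxations for CSPs. arXiv:2612.02300, 2026.

\bibitem{KMR} P.~Kothari, R.~Meka, and P.~Raghavendra. Approximating rectangles by juntas and weakly-exponential lower bounds for LP relaxations of CSPs. \emph{STOC}, 2017.

\bibitem{KMOW} P.~Kothari, R.~Mori, R.~O'Donnell, and D.~Witmer. Sum of squares lower bounds for refuting any CSP. \emph{STOC}, 2017.

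\bibitem{LRS} J.~Lee, P.~Raghavendra, and D.~Steurer. Lower bounds on the size of semidefinite programming relaxations. \emph{STOC}, 2015.

\bibitem{OAI} OpenAI. Exponential PSD rank of positively shifted matching matrices. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{ST} A.~Samorodnitsky and L.~Trevisan. A PCP characterization of NP with optimal amortized query complexity. \emph{STOC}, 2000.

\bibitem{Sch} G.~Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. \emph{FOCS}, 2008.

\bibitem{Yan} M.~Yannakakis. Expressing combinatorial optimization problems by linear programs. \emph{Journal of Computer and System Sciences}, 1991.

\end{thebibliography}

\end{document}
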